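\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\RGC}{\mathsf{RGC}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\bu}{\bullet}
\newcommand{\eps}{\varepsilon}
\newcommand{\lon}{\longrightarrow}
\newcommand{\Sat}{\mathrm{Sat}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
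\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Ribbon graphs, cusp forms and the stable cohomology\\ of the Satake compactification of $M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the rational cohomology of the Satake compactification of the moduli space of curves $M_g$ in all degrees $\leq 2g$, together with its Hodge numbers. In this range it is a polynomial algebra on generators of degrees $4j+2$. One generator of degree $4j+2$ extends the class $\kappa_{2j+1}$, and the others form the Eichler--Shimura cohomology of weight $2j+2$. Thus every cusp form for $SL_2(\Z)$ occurs in the stable cohomology.

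As a consequence we obtain a spectral sequence of mixed Hodge structures whose differentials raise the genus. It cancels all of $\bigoplus_g H^\bu_c(M_g)$ in pairs, except for the classes just listed.

The proof compares the Satake compactification with a space of surfaces and surgeries. Applied to circles instead of surfaces, the same method computes the cohomology of the Merkulov--Willwacher ribbon graph complex with its full differential $\delta+\Delta_1+\Delta_2$.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{\bf Introduction}

\subsection{On the moduli spaces of all genera taken together}
The rational cohomology of $M_g$ is known in low degrees by the theorem of Madsen and Weiss \cite{MaW}, and is largely unknown beyond them. One aim of Merkulov and Willwacher in \cite{MW} was to find structures which become visible only when all the moduli spaces are considered at once. They equipped the ribbon graph complex $(\RGC,\delta)$ with two further differentials $\Delta_1$ and $\Delta_2$, and left their geometric meaning open. The first preserves the genus and is now understood: Kalugin \cite{Ka} showed that in genus $g\geq 2$ the complex $(\RGC,\delta+\Delta_1)$ computes $H^\bu_c(M_g)$, up to a shift. The second raises the genus by one, and so suggests relations between the cohomology of different moduli spaces.

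Such relations are known in weight zero. By Chan, Galatius and Payne \cite{CGP}, $W_0H^\bu_c(M_g)$ is the cohomology of Kontsevich's graph complex. By Khoroshkin, Willwacher and \v{Z}ivkovi\'c \cite{KWZ}, almost all graph cohomology classes cancel in pairs between different loop orders. One would like to know whether some algebro-geometric mechanism pairs off the classes of all weights, and which classes are left over.

We answer both questions. The mechanism is the Satake compactification, where $M_{g-1}$ lies in the boundary of $M_g$. The classes left over are the generators of its stable cohomology, and our main result determines them.

\subsection{The stable cohomology of the Satake compactification}
Let $X_g$ be the Satake compactification of $M_g$, that is, the closure of the locus of Jacobians in the Satake compactification $A_g^{\Sat}$ of the moduli space of principally polarized abelian varieties. These projective varieties form an increasing sequence. Their union $X$ is a commutative monoid under the product of Jacobians. Hence $H^\bu(X)$ is a Hopf algebra with a mixed Hodge structure, and we write $\sP^k$ for its primitive part in degree $k$.

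Let $V$ be the standard local system of weight one on the stack $\cM_{1,1}$, and put
$$
\sE_w:=H^1_c(\cM_{1,1},\Sym^{w-2}V).
$$
Then $\sE_2=0$. For even $w\geq 4$, Eichler--Shimura theory \cite{D1} gives an exact sequence
$$
0\lon \Q(0)\lon \sE_w\lon \sS_w\lon 0 .
$$
Here $\sS_w$ is a Hodge structure of types $(w-1,0)$ and $(0,w-1)$, whose $(w-1,0)$-part is the space of cusp forms of weight $w$ for $SL_2(\Z)$.

\begin{theorem}\label{thm:A}
The restriction $H^k(X)\to H^k(X_g)$ is an isomorphism for $k\leq 2g$. The algebra $H^\bu(X)$ is the polynomial algebra on $\sP^\bu$. One has $\sP^k=0$ unless $k\equiv 2 \bmod 4$, and for every $j\geq 0$ there is an exact sequence of mixed Hodge structures
$$
0\lon \sE_{2j+2}\lon \sP^{4j+2}\lon \Q(-2j-1)\lon 0 .
$$
The surjection is the restriction to $M_g$ for large $g$, and its image is spanned by $\kappa_{2j+1}$.
\end{theorem}

In particular $X_g$ has no odd cohomology below degree $2g$. If $m_w$ denotes the dimension of the space of all modular forms of weight $w$ for $SL_2(\Z)$, then
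$$
\sum_k \dim H^k(X)\,t^k=\frac{1}{1-t^2}\prod_{j\geq 1}\frac{1}{(1-t^{4j+2})^{2m_{2j+2}}}\, .
$$

The corresponding problem for $A_g^{\Sat}$ was solved by Charney and Lee \cite{CL} in 1983. Chen and Looijenga \cite{ChL} then showed that the primitive part in degree $4j+2\geq 6$ is an extension of $\Q(-2j-1)$ by $\Q(0)$. To our knowledge the case of curves has remained open, and the answer is of a different nature. The stable cohomology of $M_g$, of $A_g$ and of $A_g^{\Sat}$ is of Tate type, whereas $H^{22}(X_g)$ involves the cusp form of weight $12$ for every $g\geq 11$.

\subsection{From stable cohomology to unstable cohomology}
We write $M_1$ for the $j$-line.

\begin{theorem}\label{thm:B}
There is a convergent spectral sequence of mixed Hodge structures
$$
E_1^{g,k}=H^k_c(M_g)\ \Longrightarrow\ \sP^k \qquad (g\geq 1),
$$
where $k$ is the total degree and $d_r$ maps $E_r^{g,k}$ to $E_r^{g+r,k+1}$.
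\end{theorem}

The first page is the whole cohomology of all the moduli spaces, and the abutment is given by Theorem \ref{thm:A}. So all classes cancel in pairs of the same Hodge type, with explicitly known exceptions.

\begin{corollary}\label{cor:B}
{\rm (i)} For every $(p,q)$ there are integers $r_k\geq 0$ such that
$$
\sum_{g\geq 1}h^{p,q}\big(H^k_c(M_g)\big)=h^{p,q}(\sP^k)+r_{k-1}+r_k\quad\text{for all } k.
$$

{\rm (ii)} For every even $w\geq 12$ the Hodge structure $\sS_w$ is a direct summand of $\bigoplus_{g<w}\gr^W_{w-1}H_c^{2w-2}(M_g)$.
\end{corollary}

Two cases of (ii) had been found by graph complex computations. Payne and Willwacher \cite{PW} found $\sS_{12}$ in $H^{22}_c(M_9)$, and Canning, Larson, Payne and Willwacher \cite{CLPW} found $\sS_{16}$ in $H^{30}_c(M_{11})$.

The closest earlier work is that of Steinebrunner \cite[\S 5]{St}, in lecture notes on work in progress, partly joint with Barkan. He filters the modular $\infty$-operad of surfaces by genus and obtains a spectral sequence relating the moduli spaces of all genera to the Madsen--Tillmann spectrum. The idea that the cobordism category forces cancellations between different genera is therefore his. His construction is homotopy theoretic. What is new in Theorem \ref{thm:B} is that the differentials come from algebraic geometry, so that they preserve Hodge structures, and that the surviving Hodge structures are determined. We do not use the results of \cite{St}.

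\subsection{The ribbon graph complex with its full differential}
We grade $\RGC$ by the number of edges and allow all connected ribbon graphs; the differential is recalled in \S\ref{sec:proofC}.

\begin{theorem}\label{thm:C}
The cohomology of $(\RGC,\delta+\Delta_1+\Delta_2)$ is one-dimensional in every odd positive degree and zero in all other degrees.
\end{theorem}

In \cite{MW} the complex $\RGC^\diamond=(\RGC[[\hbar]],\delta+\Delta_1+\hbar\Delta_2)$ governs the universal deformations of the involutive Lie bialgebra of cyclic words. Once $\hbar$ is inverted, it can be removed from the differential by rescaling each graph of genus $g$ by $\hbar^g$. Hence the $\Q[[\hbar]]$-module $H^k(\RGC^\diamond)$ has rank one for odd $k>0$ and is torsion otherwise. We expect that $\Delta_2$ induces the differential $d_1$ of Theorem \ref{thm:B} in genus $\geq 2$, but we do not prove this.

\subsection{The technical ingredients}
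There are three.

(a) Curves of genus one have infinite automorphism groups, which $X$ ignores. We rigidify every curve by a non-empty finite subset, and obtain a monoid $Y$ with an algebraic map $Y\to X$. The space of such subsets is contractible. So, rationally, $Y$ differs from $X$ only by the classifying spaces of elliptic curves, and these produce the modular forms (\S 2).

(b) We consider a space $\cW$ glued from cubes, one for each closed $d$-manifold with a set of disjoint surgeries. The construction is taken from Madsen and Weiss \cite[\S 5]{MaW}, with a single Morse index. For $d=1,2$ we compute its homology from the homotopy type of the cobordism category \cite{GMTW}, by an argument of the kind introduced by Tillmann \cite{Ti} (\S 3).

(c) For $d=2$, performing a surgery gradually amounts to pinching a curve on a Riemann surface. This gives a map $\cW\to Y$, which identifies the rational homology of the two spaces once spherical components are disregarded (\S 4). For $d=1$ the cubes are indexed by ribbon graphs.

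\subsection{Notation}
All homology, cohomology and homotopy groups are taken with rational coefficients. The symbols $M_{g,n}$ and $\Mb_{g,n}$ denote coarse moduli spaces over $\mathbb{C}$, and $\cM_{g,n}$ denotes the stack. Spaces are compactly generated. Manifolds are oriented and diffeomorphisms preserve orientation. We write $\Sym$ for the free graded commutative algebra.

For a manifold $U$ with finitely many components, $\Ran(U)$ is the space of finite subsets of $U$ which meet every component. It is the union of the spaces $\Ran_{\leq n}(U)$ of such subsets with at most $n$ elements. If $U$ is connected then $\Ran_{\leq n}(U)$ is $(n-2)$-connected \cite{Tu}. Hence $\Ran(U)$ is always weakly contractible.

\section{\bf Two commutative monoids of curves}

\subsection{Algebraic quotients}
Let $\tilde A$ be a complex variety, possibly reducible, and let $R\subset \tilde A\times\tilde A$ be a Zariski closed equivalence relation which is proper over $\tilde A$. We call the locally compact Hausdorff space $A=\tilde A/R$ an {\em algebraic quotient}. The \v{C}ech nerve of the proper surjection $\tilde A\to A$ is a simplicial variety with proper structure maps. By cohomological descent \cite{D2}, $H^\bu_c(A)$ therefore carries a mixed Hodge structure.

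A continuous map $f:A\to B$ of algebraic quotients is {\em algebraic} if the preimage of its graph in $\tilde A\times \tilde B$ is Zariski closed. If $f$ is also proper, this preimage is a second presentation of $A$, which maps properly to both $\tilde A$ and $\tilde B$. It follows that $f^*$ is a morphism of mixed Hodge structures. The same applies to pairs.

A compact algebraic quotient is semialgebraic \cite{Br}, so it can be triangulated compatibly with finitely many closed algebraic subsets. The homology of an increasing union of compact algebraic quotients is a direct limit of mixed Hodge structures.

\subsection{The Satake monoid}\label{sec:X}
The Torelli map extends to a surjective morphism $\Mb_g\to X_g$, which sends a stable curve to the Jacobian of its normalization \cite{Na}. (For $g=1$ use $\Mb_{1,1}$.) By the Torelli theorem and the unique decomposition of principally polarized abelian varieties, the points of $X_g$ are the isomorphism classes of smooth projective curves of total genus $\leq g$ without rational components. These curves may be disconnected or empty. The product on $X$ is disjoint union, and its unit is the empty curve.

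The {\em type} of a smooth curve, or of a closed surface, is the partition $\sigma$ formed by the non-zero genera of its components. We fix a total order on partitions such that $\sigma'<\sigma$ whenever $\sigma'$ has smaller sum than $\sigma$, or the same sum and more parts. Degeneration can only lower the type. So the curves of type $\leq\sigma$ form a closed subset $F_\sigma X$, and those of type $<\sigma$ form a closed subset $F_{<\sigma}X$. For $\sigma=(g_1,\ldots,g_r)$, the difference $X(\sigma)=F_\sigma X\setminus F_{<\sigma}X$ is homeomorphic to the quotient of $\prod M_{g_i}$ by a finite permutation group.

\begin{lemma}\label{lem:stab}
One has $H^k_c(M_g)=0$ for $k<2g$. The map $H^k(X)\to H^k(X_g)$ is an isomorphism for $k\leq 2g$.
\end{lemma}

\begin{proof}
For $g=1$ the first claim is clear. For $g\geq 2$ it is Poincar\'e dual to the vanishing of $H^i(M_g)$ for $i>4g-6$ \cite{Har,CFP,MSS}. The set $X_h\setminus X_{h-1}$ is the union of the $X(\sigma)$ with $\sigma$ a partition of $h$. Hence $H^k(X_h,X_{h-1})=0$ for $k<2h$, and so $H^k(X,X_g)=0$ for $k\leq 2g+1$.
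\end{proof}

\subsection{The rigidified monoid}\label{sec:Y}
Let $Y$ be the set of isomorphism classes of pairs $(C,Q)$, where $C$ is a curve as in \S\ref{sec:X} and $Q\in\Ran(C)$. Let $Y^{\leq n}$ be the subset where $-\chi(C\setminus Q)\leq n$.

Let $\tilde Y^{\leq n}$ be the disjoint union of the products $\prod_i \Mb_{g_i,n_i}$ with $g_i,n_i\geq 1$ and $\sum (2g_i-2+n_i)\leq n$. There is a surjection $\tilde Y^{\leq n}\to Y^{\leq n}$: normalize the curve, take for $Q$ the markings and the preimages of the nodes, and discard the rational components.

Two stable curves have the same image exactly when both are obtained from one collection of stable pointed curves of positive genus by adding stable rational curves and gluing markings in pairs. Thus the equivalence relation is a finite union of images of projective varieties, and $Y^{\leq n}$ is a compact algebraic quotient. We give $Y=\bigcup Y^{\leq n}$ the direct limit topology. It is a commutative monoid under disjoint union, and forgetting $Q$ defines an algebraic homomorphism
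$$
p:Y\lon X .
$$
We write $Y_g$, $F_\sigma Y$, $F_{<\sigma}Y$ and $Y(\sigma)$ for the preimages of the corresponding subsets of $X$.

Let $\Theta$ be a closed surface of type $\sigma$ without spherical components, and let $\cJ(\Theta)$ be its space of complex structures. Then
\begin{equation}\label{eq:stratum}
Y(\sigma)=\big(\cJ(\Theta)\times\Ran(\Theta)\big)/\Diff(\Theta)
\end{equation}
as topological spaces. Indeed, for bounded $\#Q$ both sides receive surjections with the same fibres from a finite union of moduli spaces of curves with rational tails. These spaces are proper over $X(\sigma)$, so both surjections are proper, and hence are quotient maps.

\subsection{The genus filtration on homotopy groups}\label{sec:pi}
Let $A$ be a connected commutative monoid which is an increasing union of compact algebraic quotients, with algebraic product. By the Milnor--Moore theorem, $H_\bu(A)=\Sym(\pi_\bu A)$. The homomorphism $a\mapsto a^2$ acts by $2$ on $\pi_\bu A$, and hence by $2^r$ on $\Sym^r$. So $\pi_\bu A$ is its eigenspace in $H_\bu(A)$ for the eigenvalue $2$. If $A'\subset A$ is a closed submonoid of the same kind, the five lemma identifies $\pi_\bu(A,A')$ with the generalized $2$-eigenspace in $H_\bu(A,A')$.

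In this way the homotopy groups acquire mixed Hodge structures. These are compatible with long exact sequences and with algebraic homomorphisms. The dual of $\pi_kA$ is the primitive part of $H^k(A)$.

Now let $A$ be $X$ or $Y$. Denote by $A[g]$ the closed submonoid of curves all of whose components have genus $\leq g$. It is connected, since each of its curves can be degenerated within it to the empty curve. Put $\partial A_g=A_g\cap A[g-1]$. Then $A_g\setminus\partial A_g$ is the stratum $A(g)$ of connected curves of genus $g$.

\begin{lemma}\label{lem:DT}
For $g\geq 1$ there are isomorphisms $\pi_k(A[g],A[g-1])\cong H_k(A_g,\partial A_g)$, compatible with $p$ and with mixed Hodge structures.
\end{lemma}

\begin{proof}
Recording the components of genus exactly $g$ defines an algebraic homomorphism
$$
q:A[g]\lon \SP^\infty(A_g/\partial A_g)
$$
to the infinite symmetric product. Its fibre over the base point is $A[g-1]$. We check that $q$ is a quasifibration by the argument of Dold and Thom \cite{DT}. Over $\SP^n\setminus\SP^{n-1}$ it is a product with fibre $A[g-1]$. Choose a deformation $h_t$ of the identity of $A_g$ which fixes $\partial A_g$ pointwise, and such that $h_1$ maps a neighbourhood of $\partial A_g$ into $\partial A_g$. It extends to a deformation of $A[g]$ through homomorphisms fixing $A[g-1]$. This covers a deformation of a neighbourhood of $\SP^{n-1}$ in $\SP^n$ into $\SP^{n-1}$. On the fibres of $q$, the map $h_1$ is multiplication by an element of the connected monoid $A[g-1]$, so it is a homotopy equivalence. By induction on $n$, the criteria of \cite{DT} show that $q$ is a quasifibration.

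Hence $\pi_k(A[g],A[g-1])\cong\pi_k\SP^\infty(A_g/\partial A_g)$. By the Dold--Thom theorem, the inclusion of $A_g/\partial A_g$ followed by the projection to the $2$-eigenspace identifies $H_k(A_g,\partial A_g)$ with this group.
\end{proof}

\begin{proposition}\label{prop:XY}
{\rm (i)} The dual of $\pi_k(X[g],X[g-1])$ is $H^k_c(M_g)$.

{\rm (ii)} The map $p$ induces an isomorphism $\pi_\bu(Y,Y[1])\to\pi_\bu(X,X[1])$.

{\rm (iii)} The map $\pi_2(Y[1])\to\pi_2(X[1])$ is an isomorphism. The dual of $\pi_{4j+1}(Y[1])$ is $\sE_{2j+2}$. All other homotopy groups of $Y[1]$ vanish.
\end{proposition}

\begin{proof}
Part (i) is Lemma \ref{lem:DT} for $A=X$. For $A=Y$ we need the compactly supported cohomology of $Y(g)\cap Y^{\leq n}$ for large $n$. If $g\geq 2$, this space is proper over $M_g$ with fibres $\Ran_{\leq n-2g+2}(C)/\Aut(C)$. The fibres are acyclic in a range of degrees which grows with $n$. So $H_\bu(Y_g,\partial Y_g)\to H_\bu(X_g,\partial X_g)$ is an isomorphism, and (ii) follows from Lemma \ref{lem:DT} by induction on $g$.

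For $g=1$ let $\cE\to\cM_{1,1}$ be the universal elliptic curve. It acts by translations, with finite stabilizers, on the fibrewise space $\Ran_{\leq n}(\cE)$. The coarse quotient is $Y(1)\cap Y^{\leq n}$. We may therefore compute its compactly supported cohomology from the nerve of the action groupoid. This nerve maps to the nerve $B\cE$ of $\cE$, by algebraic maps of spaces proper over $\cM_{1,1}$. On each fibre the map is a cohomology isomorphism in a range growing with $n$. For an elliptic curve $E$, the cohomology of $BE$ is the polynomial algebra on $H^1(E)$ placed in degree $2$. Therefore
$$
\pi_k(Y[1])^\vee\cong\bigoplus_{i\geq 0}H_c^{k-2i}(\cM_{1,1},\Sym^iV).
$$
Here the Leray spectral sequence degenerates and splits, because multiplication by $2$ on $\cE$ acts by $2^i$ on the $i$-th term. The term $i=0$ is $H^k_c(M_1)$. The terms with $i$ odd vanish. For $i=2j>0$ only $H^1_c$ is non-zero, and it contributes $\sE_{2j+2}$ in degree $4j+1$.
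\end{proof}

It remains to compute the homotopy groups of $Y$. This takes the next two sections.

\section{\bf Surgery spaces and cobordism categories}

\subsection{Cubical diagrams}\label{sec:cubes}
By a moduli space of manifolds we mean the classifying space of the topological groupoid of these manifolds and their diffeomorphisms. All diagrams below come from gluing operations on such groupoids. We regard them as diagrams in the $\infty$-category of spaces.

Consider the category whose objects are finite sets, and in which a morphism $T\to T'$ is an injection $T'\to T$ together with a function from the complement of its image to $\{0,1\}$. A {\em cubical diagram} $F$ is a functor from this category to spaces. It consists of spaces $F_T$, relabelling maps, and commuting face maps $d^0_i,d^1_i:F_T\to F_{T\setminus i}$.

The {\em realization} $|F|$ is the homotopy coend of $F_T\times[0,1]^T$, in which the faces $t_i=0$ and $t_i=1$ are attached by $d^0_i$ and $d_i^1$. We call the coordinates $t_i$ {\em weights}. Realization commutes with homotopy colimits. The filtration by $\#T$ gives a first quadrant spectral sequence
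\begin{equation}\label{eq:E1}
E^1_{m,q}=\big(H_q(F_{\{1,\ldots,m\}})\otimes\sgn_m\big)_{\bS_m}\ \Longrightarrow\ H_{m+q}(|F|),
\end{equation}
whose first differential is $\sum_i(-1)^{i-1}(d_i^1-d_i^0)$.

\subsection{The surgery space}
Let $d\in\{1,2\}$, and fix a number $L>0$, to be specified in \S\ref{sec:thin}. The manifolds
$$
N=S^{d-1}\times[-L,L]\qquad\text{and}\qquad N'=D^d\times\{-L,L\}
$$
have the same boundary, and we orient them so that it inherits the same orientation from both. The group $O(d)$ acts on both by $r(z,t)=(rz,\det(r)\,t)$, preserving orientations. A {\em neck} in a $d$-manifold is an $O(d)$-orbit of oriented embeddings of $N$ into its interior. The image of $S^{d-1}\times 0$ is the {\em core} of the neck. {\em Surgery} on the neck replaces $N$ by $N'$, using fixed equivariant collars.

Let $\cB$ be the $d$-dimensional oriented cobordism category, restricted to null-cobordant objects. Its morphism spaces are the moduli spaces of cobordisms. For an object $S$, let $\cW_T(S)$ be the moduli space of compact $d$-manifolds with boundary $S$ and with disjoint necks indexed by $T$. The manifolds need not be connected. Let $d^0_i$ forget the $i$-th neck, and let $d^1_i$ perform surgery on it. We obtain a cubical diagram, with realization $\cW(S)$. Gluing cobordisms to the boundary makes $\cW(S)$ a functor of $S\in\cB$.

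The {\em surgery space} is $\cW:=\cW(\emptyset)$, and we abbreviate $\cW_T(\emptyset)$ to $\cW_T$. Disjoint union makes $\cW$ an $E_\infty$-space. Let $s$ denote the sphere $S^d$ without necks, and also the operation of adding it as a new component. Every non-empty closed $d$-manifold can be turned into a union of spheres by surgeries, and one sphere can be turned into two. So all non-empty closed manifolds lie in the same component of $\cW$, and adding any of them is homotopic to $s$. In particular $s^2\simeq s$.

\subsection{A fibre sequence}
Put $\cW^\circ:=\cW(S^{d-1})$.

\begin{lemma}\label{lem:const}
Every cobordism between non-empty objects $S,S'$ induces an equivalence $\cW(S)\to\cW(S')$. The space $\cW^\circ$ is a connected $H$-space, and adding a disc induces an isomorphism $H_\bu(\cW)[s^{-1}]\cong H_\bu(\cW^\circ)$.
\end{lemma}

\begin{proof}
Since $d\leq 2$, the manifold $S$ bounds a union of discs. Let $c:\cW\to\cW(S)$ add these discs as new components, and let $u:\cW(S)\to\cW$ glue them, with reversed orientation, to the boundary. Then $uc\simeq s$.

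We claim that $cu\simeq\mathrm{id}$. Attach to the boundary a cylinder $S\times[0,1]$ containing one neck parallel to the boundary of each disc, and give all these necks the weight $t$. For $t=0$ this map is homotopic to the identity, and for $t=1$ it is $cu$.

It follows that $cs\simeq cuc\simeq c$. Let $c',u'$ be the corresponding maps for $S'$, and let $f$ be the map induced by a cobordism. The map $u'fc$ adds a non-empty closed manifold. Hence $f\simeq c'(u'fc)u\simeq c'su\simeq c'u$, and $cu'$ is a homotopy inverse of $f$.

Now take $S=S^{d-1}$. The maps $c$ and $u$ exhibit $H_\bu(\cW^\circ)$ as the image of the idempotent $s$ on $H_\bu(\cW)$, and this image is $H_\bu(\cW)[s^{-1}]$. In degree zero it is $\Q$, so $\cW^\circ$ is connected. The product $(x,y)\mapsto c(ux\sqcup uy)$ has the disc as a homotopy unit.
\end{proof}

Let $\cL$ be the realization of the cubical diagram $T\mapsto BO(d)^T$ in which both kinds of face maps are the projections.

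\begin{proposition}\label{prop:fib}
There is a homotopy fibre sequence $\cW^\circ\to\cL\to|\cB|$, where $|\cB|$ is the classifying space of $\cB$. The composite $\cB(\emptyset,\emptyset)\to\Omega|\cB|\to\cW^\circ$ sends a closed manifold to its disjoint union with a disc.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:const}, the functor $S\mapsto\cW(S\sqcup S^{d-1})$ sends every morphism of $\cB$ to an equivalence. Its value $\cW^\circ$ at $\emptyset$ is therefore the homotopy fibre of the map from its homotopy colimit to $|\cB|$. Endomorphisms of $\emptyset$ act on this fibre by disjoint union, which gives the second claim.

To identify the homotopy colimit, fix $T$. Each neck is an $O(d)$-torsor, so there is a map
$$
\cW_T(S\sqcup S^{d-1})\lon BO(d)^T
$$
which is natural in $S$ and $T$. Its homotopy fibre is the moduli space of manifolds with parametrized necks. Removing the interiors of the necks identifies this fibre with the morphism space $\cB(S^{d-1}\sqcup (T\times\partial N),S)$. This is a corepresentable functor of $S$, so its homotopy colimit is contractible. Hence $\hocolim_S\cW_T(S\sqcup S^{d-1})\simeq BO(d)^T$, naturally in $T$, and we conclude by realizing.
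\end{proof}

\subsection{Removing inessential necks}
In this subsection $d=2$. A neck is {\em essential} if its core does not bound a disc. Surgery on an essential neck lowers the type of a closed surface. Surgery on an inessential neck splits off a sphere and preserves the type. So the surfaces of type $\leq\sigma$ and of type $<\sigma$ form subdiagrams, with realizations $F_\sigma\cW$ and $F_{<\sigma}\cW$.

Between them lies the space $F'_\sigma\cW$. It is obtained by adding to $F_{<\sigma}\cW$ only those surfaces of type $\sigma$ which have no spherical components and no inessential necks.

\begin{lemma}\label{lem:iness}
The map $H_\bu(F'_\sigma\cW,F_{<\sigma}\cW)\to H_\bu(F_\sigma\cW,F_{<\sigma}\cW)[s^{-1}]$ is an isomorphism. In particular, for the empty partition, $H_\bu(F_\emptyset\cW)[s^{-1}]=\Q$.
\end{lemma}

\begin{proof}
We show that the map is an isomorphism on the second page of \eqref{eq:E1}. Let $\sC$ be the first page for $\cW$, graded by total degree. By the K\"unneth formula it is a free graded commutative dg algebra, generated by the classes of connected surfaces. The first page for the pair $(F_\sigma\cW,F_{<\sigma}\cW)$ is the subquotient $\sC_\sigma$ spanned by the monomials of type $\sigma$.

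{\em Step 1: linearization.} The only generators of genus zero and degree $\leq 1$ are $s$ and the class $e$ of a sphere with one neck. The differential of $e$ is $s^2-s$. So the map $\Q[s^{\pm1},e]\to\Q$ given by $s\mapsto 1$, $e\mapsto 0$ is a quasi-isomorphism. The dg module $\sC_\sigma[s^{-1}]$ over this algebra is bounded below and free as a graded module. It is therefore quasi-isomorphic to its quotient $\sC_\sigma/(s-1,e)$.

Write $\sG_g$ for the span of the remaining generators of genus $g$. Filter $\sC_\sigma/(s-1,e)$ by the number of factors from $\sG_0$. Since $\sG_0$ lies in degrees $\geq 2$, the differential does not decrease this number, and the filtration is finite in each degree. The associated graded complex is
$$
\Sym(\sG_0)\otimes\bigotimes_{g\geq 1}\Sym^{a_g}(\sG_g),
$$
where $a_g$ is the multiplicity of $g$ in $\sigma$. Its differential is induced by the part $\partial:\sG_g\to\sG_g$ of the original differential which is linear and preserves the genus.

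{\em Step 2: the linear differential.} Call a neck {\em innermost} if its core bounds a disc containing no other neck. Suppose first that $g>0$, or that $g=0$ and there are at least two necks. Such a disc is then unique. Surgery on the $i$-th neck contributes to $\partial$ only if it splits off a sphere without necks, that is, only if the neck is innermost. The contribution is then the map which performs the surgery and discards that sphere. This map replaces one disc by another. Since $\Diff_\partial(D^2)$ is contractible, it is homotopic to $d^0_i$, and the two terms cancel. Thus
\begin{equation}\label{eq:lin}
\partial=-\sum_{i\ \text{not innermost}}(-1)^{i-1}d^0_i .
\end{equation}

On a sphere with two necks both necks are innermost, so $\partial$ vanishes there. The spheres with at most one neck therefore form a direct summand of $\sG_0$. This summand is $H_{>0}(BO(2))\to H_{>0}(BSO(3))$. Here $d^0_1$ is induced by the inclusion $O(2)\subset SO(3)$ and is an isomorphism. Each of the two spheres produced by surgery contributes $d^0_1$ to the linear term, as one sees on the double cover $BSO(2)$. So $\partial=2d^0_1-d^0_1$, and the summand is acyclic.

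{\em Step 3: a contracting homotopy.} Return to the cases covered by \eqref{eq:lin}. Forgetting a neck which is not innermost does not change the set of innermost necks. Indeed, if a neck is the only one inside some disc, then it is itself innermost. So the complex splits according to the number $n$ of innermost necks. One has $n=0$ exactly when all necks are essential.

For an innermost neck $a$, let $h_a$ insert a new neck parallel to $a$, just outside the disc bounded by $a$, and place it first in the ordering. This involves a contractible choice, so it is well defined on homology. The new neck is not innermost, and the status of the old necks does not change. Put $h=\sum_a h_a$. Forgetting the new neck undoes $h_a$, and forgetting an old neck which is not innermost commutes with $h_a$. Hence \eqref{eq:lin} gives $\partial h+h\partial=-n\cdot\mathrm{id}$.

So $\sG_0$ is acyclic, and for $g>0$ the complex $\sG_g$ is quasi-isomorphic to its summand with only essential necks. The monomials of type $\sigma$ in these summands form exactly the first page for $(F'_\sigma\cW,F_{<\sigma}\cW)$.
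\end{proof}

\subsection{The homology of the surgery spaces}
Galatius, Madsen, Tillmann and Weiss \cite{GMTW} identify $|\cB|$ with the base component of $\Omega^{\infty-1}MTSO(d)$. We use the following consequences. For $d=1$ this space is $Q_0S^0$, so $\pi_\bu|\cB|=0$ rationally. For $d=2$ the group $\pi_k|\cB|$ is $\Q$ for odd $k$ and zero for even $k$. In that case each component of $\Omega|\cB|$ has cohomology $\Q[\kappa_1,\kappa_2,\ldots]$, and the $\kappa_i$ restrict to the Miller--Morita--Mumford classes on $\cB(\emptyset,\emptyset)$.

\begin{proposition}\label{prop:W}
For $d=1$, $H_\bu(\cW)[s^{-1}]$ is an exterior algebra on one generator of degree $1$. For $d=2$ its Poincar\'e series is $\prod_{j\geq 0}(1-t^{4j+2})^{-1}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:const} it is enough to find the homotopy groups of the $H$-space $\cW^\circ$.

The space $\cL$ is a connected $H$-space. Its spectral sequence \eqref{eq:E1} is multiplicative, and the first page is freely generated by $H_\bu(BO(d))$ in the column $m=1$. The first differential vanishes because $d^0_i=d^1_i$, so the spectral sequence degenerates. Thus $\pi_k\cL=\Q$ for $k=1$ if $d=1$, and for all $k\equiv 1\bmod 4$ if $d=2$. The other homotopy groups vanish. For $d=1$ the claim now follows from Proposition \ref{prop:fib}.

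For $d=2$ we get exact sequences
$$
0\lon\pi_{2i+1}\cW^\circ\lon\pi_{2i+1}\cL\lon\pi_{2i+1}|\cB|\stackrel{\beta_i}{\lon}\pi_{2i}\cW^\circ\lon 0 .
$$
For odd $i$ they give $\pi_{2i}\cW^\circ=\Q$ and $\pi_{2i+1}\cW^\circ=0$. It remains to prove that $\beta_{2j}=0$, since then $\pi_{4j}\cW^\circ=\pi_{4j+1}\cW^\circ=0$. For $j=0$ this holds because $\cW^\circ$ is connected.

Suppose that $\beta_{2j}\neq 0$ for some $j\geq 1$. Consider the component of $\Omega|\cB|$ which contains the union of $j$ spheres. The Hurewicz map of $\cW^\circ$ is injective. So some class $x\in H^{4j}(\cW^\circ)$ pulls back to $\kappa_{2j}$ plus decomposable classes on this component. On $BSO(3)^j$ the odd $\kappa$-classes vanish, and $\kappa_{2i}$ is twice the $i$-th power sum of the $j$ Pontryagin classes. The first $j$ power sums are algebraically independent. Hence $x$ is non-zero on $BSO(3)^j$. On the other hand, by Proposition \ref{prop:fib} the map $H_\bu(BSO(3)^j)\to H_\bu(\cW^\circ)$ factors through $H_\bu(F_\emptyset\cW)[s^{-1}]$. By Lemma \ref{lem:iness} this vanishes in positive degrees, a contradiction.
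\end{proof}

\section{\bf The cohomology of the rigidified monoid}

Throughout this section $d=2$.

\subsection{The stretching map}
Give $N$ its flat conformal structure. Regard the two discs of $N'$ as half-infinite cylinders, each compactified by its centre, and choose the collars used for surgery accordingly. The action of $O(2)$ is then holomorphic.

A {\em decoration} of a closed surface with necks is a pair $(J,Q)$. Here $J$ is a complex structure which is standard on the necks. The set $Q$ is a finite subset of the complement of the necks which meets every component of that complement. Decorations form a weakly contractible space. The face $d^0_i$ keeps the decoration. The face $d^1_i$ extends $J$ in the standard way over $N'$ and adds the two centres to $Q$. So decorated surfaces form a cubical diagram equivalent to the original one, and from now on we use it as our model for $\cW$.

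Take a decorated surface and weights $t\in[0,1]^T$. If $t_i<1$, lengthen the $i$-th neck by inserting a flat cylinder of length $t_i/(1-t_i)$ along its core. If $t_i=1$, apply $d^1_i$. Finally discard all spherical components. The result is a point of $Y$. The construction is invariant under isomorphisms and compatible with both kinds of faces.

\begin{lemma}
This construction defines a continuous map $\phi:\cW\to Y$, with $\phi s=\phi$ and $\phi(F_\sigma\cW)\subset F_\sigma Y$.
\end{lemma}

\begin{proof}
Only continuity needs proof. Fix the surface and its necks, and let $(J_m,Q_m,t_m)$ converge to $(J,Q,t)$ with $\#Q_m$ bounded. Let $C_m$ and $C$ be the stretched curves, with a node for each neck of weight $1$. We ignore connected components of arithmetic genus zero. It is enough to find a convergent subsequence, with the correct limit, in every subsequence of the images. So we may assume that $\#Q_m$ is constant, that the points of $Q_m$ are numbered and converge, and that the stabilizations of $(C_m,Q_m)$ converge in $\tilde Y^{\leq n}$ for some $n$.

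Stretching is the plumbing construction, so $C_m$ converges to $C$ as a nodal curve. The stable limit is therefore obtained from $(C,Q)$ by attaching trees of rational curves at those points of $Q$ where markings collide, and stabilizing. Every irreducible component of $C_m$ and of $C$ contains a marking. Hence stabilization contracts only rational tails, and leaves a marking in place of each. Neither operation changes the positive genus components of the normalization or their sets of special points. The claim now follows from the continuity of $\tilde Y^{\leq n}\to Y$.
\end{proof}

\subsection{Necks and short geodesics}\label{sec:thin}
Let $\Theta$ be a non-empty closed surface without spherical components. A complex structure determines a metric on $\Theta$ which is hyperbolic on the components of genus $\geq 2$ and flat of area one on the tori. Let $\ell_\alpha$ be the geodesic length of an isotopy class $\alpha$ of essential simple closed curves. By a {\em multicurve} we mean a non-empty set of such classes with disjoint representatives. Multicurves form a poset $\cP$.

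By the collar lemma we can fix $0<\eps<1$, independent of $\Theta$, such that the classes with $\ell_\alpha<\eps$ always have disjoint representatives. An embedded annulus of modulus $\mu$ with core $\alpha$ forces $\ell_\alpha\leq\pi/\mu$ in the hyperbolic case, and $\ell^2_\alpha\leq 1/\mu$ in the flat case. We choose $L$ so large that the core of an essential neck always has $\ell_\alpha<\eps$.

Let $Z_T$ be the space of decorated systems of essential necks on $\Theta$, indexed by $T$. Thus $Z_\emptyset=\cJ(\Theta)\times\Ran(\Theta)$. Let $Z^\eps\subset Z_\emptyset$ be the open subset where some $\ell_\alpha$ is less than $\eps$. Put
$$
K=\hocolim_{T\neq\emptyset}Z_T ,
$$
taken over the relabellings and the maps $d^0_i$. Forgetting all necks maps $K$ to $Z^\eps$. The following is a variant of the description of the thin part of Teichm\"uller space by the curve complex, see \cite{Iv}.

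\begin{lemma}\label{lem:thin}
The map $K\to Z^\eps$ is a weak equivalence. So is the inclusion $Z^{\eps'}\subset Z^\eps$ for $0<\eps'<\eps$.
\end{lemma}

\begin{proof}
For $\gamma\in\cP$ let $U_\gamma\subset Z_\emptyset$ be the set where $\ell_\alpha<\eps$ for all $\alpha\in \gamma$. The space $\cJ(\Theta)$ is a bundle with contractible fibres over Teichm\"uller space \cite{EE}. Using Fenchel--Nielsen coordinates, and horoballs for the tori, we see that $U_\gamma$ is weakly contractible. So both maps
$$
Z^\eps\longleftarrow\hocolim_{\gamma}U_\gamma\lon|\cP|
$$
are weak equivalences. This holds for $\eps'$ as well, which proves the second claim.

Assigning to a system of necks the multicurve formed by its cores lifts $K\to Z^\eps$ to $\hocolim U_\gamma$. It remains to show that $K\to|\cP|$ is a weak equivalence. Let $K_\gamma$ be the part of $K$ where all cores belong to $\gamma$. By Quillen's Theorem A it suffices to show that each $K_\gamma$ is weakly contractible.

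For the classes $\alpha\in \gamma$ choose disjoint open annuli, foliated by circles of class $\alpha$. If $\alpha$ lies on a torus, foliate the whole torus instead. Let $I$ be the space of all leaves; it is a non-empty union of open intervals and circles. Passing from decorated necks to their cores is a weak equivalence onto the space of $T$-indexed systems of disjoint circles with classes in $\gamma$. That space contains the configuration space $\Conf_T(I)$, and the inclusion is also a weak equivalence. To see this, add one circle at a time and compare the fibres. By \cite{Gr}, the space of circles isotopic to a given non-contractible circle in a compact surface is contractible, except in a torus, where it is equivalent to the circle of leaves. Hence
$$
K_\gamma\simeq K(I):=\hocolim_{T\neq\emptyset}\Conf_T(I).
$$

Suppose that $I$ has an interval component. Shorten it to obtain $I'\subset I$, and pick $x\in I\setminus I'$. The map $K(I')\to K(I)$ is an equivalence. It is also null-homotopic: first add the point $x$, then forget all other points. So $K(I)$ is contractible. In general $\Conf_T(I)$ is covered, naturally in $T$, by the open sets $\Conf_T(I\setminus x)$ with $x\in I$. Thus $K(I)$ is the homotopy colimit of the spaces $K(I\setminus F)$ over the non-empty finite subsets $F\subset I$. These spaces are contractible, and so is the indexing poset.
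\end{proof}

\subsection{The comparison theorem}

\begin{theorem}\label{thm:comp}
The map $\phi$ induces an isomorphism $H_\bu(\cW)[s^{-1}]\to H_\bu(Y)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:iness} and induction on $\sigma$, it suffices to show that
\begin{equation}\label{eq:gr}
\phi_*:H_\bu(F'_\sigma\cW,F_{<\sigma}\cW)\lon H_\bu(F_\sigma Y,F_{<\sigma}Y)
\end{equation}
is an isomorphism. For the empty partition both sides are the homology of a point. Otherwise take $\Theta$ of type $\sigma$ as in \S\ref{sec:thin}, and put $D=\Diff(\Theta)$. We identify both sides of \eqref{eq:gr} with the equivariant homology $H^D_\bu(Z_\emptyset,Z^\eps)$.

{\em The source.} Let $K^+$ be obtained by gluing the spaces $Z_T\times[0,1]^T$ along relabellings and along the faces $t_i=0$ only. Scaling the weights to zero deforms $K^+$ to $Z_\emptyset$. The union of the faces $t_i=1$ of $[0,1]^T$ is contractible for $T\neq\emptyset$ and empty for $T=\emptyset$. So the subspace of $K^+$ where some weight equals $1$ is a model for $K$. The space $F'_\sigma\cW$ is obtained from $F_{<\sigma}\cW$ by attaching the homotopy orbit space $K^+_{hD}$ along $K_{hD}$. By Lemma \ref{lem:thin}, the source of \eqref{eq:gr} is therefore
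$$
H^D_\bu(K^+,K)\cong H^D_\bu(Z_\emptyset,Z^\eps).
$$

{\em The target.} By \eqref{eq:stratum} we have $Y(\sigma)=Z_\emptyset/D$. The action of $D$ on $\cJ(\Theta)$ has slices \cite{EE}. Its stabilizers are compact Lie groups, which act on $\Ran(\Theta)$ with finite stabilizers. So on invariant open subsets of $Z_\emptyset$, homotopy orbits and orbits have the same rational homology. Put $Y^\eps=F_{<\sigma}Y\cup (Z^\eps/D)$. By Mumford's compactness criterion this is an open subset of $F_\sigma Y$, and excision gives
$$
H_\bu(F_\sigma Y,Y^\eps)\cong H^D_\bu(Z_\emptyset,Z^\eps).
$$
By Lemma \ref{lem:thin} these groups do not change when $\eps$ decreases. The same holds after intersecting with $Y^{\leq n}$, because the condition defining $Z^\eps$ involves only $J$. Inside the compact polyhedron $F_\sigma Y\cap Y^{\leq n}$, the sets $Y^{\eps'}$ cut out a basis of neighbourhoods of the subpolyhedron $F_{<\sigma}Y\cap Y^{\leq n}$. Letting $\eps'\to 0$ and then $n\to\infty$, we find that
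$$
H_\bu(F_\sigma Y,F_{<\sigma}Y)\lon H_\bu(F_\sigma Y,Y^\eps)
$$
is an isomorphism.

{\em The map.} For $\tau\in[0,1]$, multiply all weights by $\tau$ and then apply $\phi$. This is a $D$-invariant homotopy of maps $K^+\to F_\sigma Y$. It keeps $K$ inside $Y^\eps$, since every point of $K$ carries an essential neck. At $\tau=0$ it is the projection $K^+\to Z_\emptyset\to Y(\sigma)$. So under our identifications the map \eqref{eq:gr} is the identity.
\end{proof}

\begin{corollary}\label{cor:Y}
One has $\pi_k(Y)=0$ unless $k=4j+2$. The dual of $\pi_{4j+2}(Y)$ is $\Q(-2j-1)$. For large $g$, the natural map $M_{g,1}\to Y$ sends this dual isomorphically onto the line spanned by the pullback of $\kappa_{2j+1}$ from $M_g$.
\end{corollary}

\begin{proof}
Since $H_\bu(Y)=\Sym(\pi_\bu Y)$, Theorem \ref{thm:comp} and Proposition \ref{prop:W} show that $\pi_k(Y)$ is one-dimensional for $k=4j+2$ and zero otherwise. The stable cohomology of $A_g^{\Sat}$ contains a primitive class which extends the component $\mathrm{ch}_{2j+1}$ of the Chern character of the Hodge bundle \cite[Theorem 1.2]{ChL}. Its pullback to $Y$ is primitive. Its further pullback to $M_{g,1}$ is a non-zero multiple of the pullback of $\kappa_{2j+1}$ \cite{Mu}. This class is non-zero for large $g$, by \cite{Mi} and the injectivity of $H^\bu(M_g)\to H^\bu(M_{g,1})$. Being algebraic, it spans a copy of $\Q(-2j-1)$.
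\end{proof}

\section{\bf Proofs of the main Theorems}

\subsection{Proof of Theorem \ref{thm:A}}
The stable range is given by Lemma \ref{lem:stab}. By Proposition \ref{prop:XY}(ii), the long exact sequences of the pairs $(Y,Y[1])$ and $(X,X[1])$ combine into an exact sequence of mixed Hodge structures
$$
\cdots\lon\pi_k(Y[1])\lon\pi_k(Y)\oplus\pi_k(X[1])\lon\pi_k(X)\lon\pi_{k-1}(Y[1])\lon\cdots .
$$
By Proposition \ref{prop:XY}(i) the only non-zero homotopy group of $X[1]$ is $\pi_2$. By part (iii) it cancels against $\pi_2(Y[1])$. The remaining homotopy groups of $Y[1]$ lie in degrees $4j+1$. Those of $Y$ lie in degrees $4j+2$, by Corollary \ref{cor:Y}. Hence $\pi_k(X)=0$ unless $k=4j+2$, and there are exact sequences
$$
0\lon\pi_{4j+2}(Y)\lon\pi_{4j+2}(X)\lon\pi_{4j+1}(Y[1])\lon 0 .
$$
Their duals are the sequences of the Theorem. The description of the surjection follows from Corollary \ref{cor:Y}. Finally, $H_\bu(X)=\Sym(\pi_\bu X)$ is primitively generated in even degrees and of finite type, so its dual is the polynomial algebra on $\sP^\bu$. \hfill$\Box$

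\subsection{Proof of Theorem \ref{thm:B} and Corollary \ref{cor:B}}
The homotopy groups of the filtration $X[0]\subset X[1]\subset\cdots$ of $X$ form an exact couple. By \S\ref{sec:pi} it is an exact couple of mixed Hodge structures. By Proposition \ref{prop:XY}(i), the dual spectral sequence has $E_1^{g,k}=H^k_c(M_g)$. For fixed $k$ only the genera $g\leq k/2$ contribute, by Lemma \ref{lem:stab}. So it converges to $\pi_k(X)^\vee=\sP^k$. This proves the Theorem.

For part (i) of the Corollary, let $r_k$ be the total rank, in Hodge type $(p,q)$, of all differentials leaving degree $k$. For part (ii), Theorem \ref{thm:A} gives $\gr^W_{w-1}\sP^{2w-2}=\sS_w$. This Hodge structure is therefore a successive extension of subquotients of the groups $\gr^W_{w-1}H_c^{2w-2}(M_g)$, one for each $g\leq w-1$. The claim follows because pure polarizable Hodge structures are semisimple. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:C}}\label{sec:proofC}
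Let $\sR$ be the vector space spanned by connected ribbon graphs, with vertices of any valence, and with an ordering of the edges up to sign. It is graded by the number of edges, and $\RGC$ is its graded dual. The part $\sR_0$ is spanned by the single vertex.

For an edge $e$ of $\Gamma$, write $\Gamma\setminus e$ for its deletion and $\Gamma/e$ for its contraction. Contracting a loop splits its vertex into two, one for each side of the loop. Put
$$
\partial\Gamma=\sum_i(-1)^{i-1}\big(\Gamma/e_i-\Gamma\setminus e_i\big).
$$
In this formula a disconnected graph $\Gamma_1\sqcup\Gamma_2$ stands for $\eta(\Gamma_1)\Gamma_2+\eta(\Gamma_2)\Gamma_1$, where $\eta$ equals $1$ on the single vertex and $0$ on all other graphs.

Up to an overall sign and the normalization of the basis, the dual of $\partial$ is the differential $\delta+\Delta_1+\Delta_2$ of \cite[\S 4.3]{MW}. That differential is the commutator with the sum of the two one-edge graphs. One half of the commutator attaches a new edge in all possible ways and is dual to deletion. The other half is dual to contraction. Contractions of non-loops give $\delta$, deletions of edges between two different boundaries give $\Delta_1$, and the remaining terms give $\Delta_2$. The terms involving $\eta$ cancel the contributions of univalent vertices and of boundaries of length one.

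Now take $d=1$ in \S 3. A closed oriented $1$-manifold with necks determines a ribbon graph, possibly disconnected. The circles are its vertices, and the two intervals of a neck are the two halves of an edge. The face $d^0_i$ is deletion and the face $d^1_i$ is contraction.

Let $M=\cW_\emptyset$ be the $E_\infty$-space of closed $1$-manifolds without necks. Discarding all circles without necks gives a cubical diagram $\overline{\cW}_T$, and $\cW_T\simeq\overline{\cW}_T\times M$ as $M$-spaces. So the realization $\overline{\cW}$ is the homotopy quotient of $\cW$ by $M$, and there is a multiplicative bar spectral sequence
$$
\Tor^{H_\bu(M)}\big(H_\bu(\cW),\Q\big)\ \Longrightarrow\ H_\bu(\overline{\cW}).
$$
Since $\Diff(S^1)\simeq SO(2)$, we have $H_\bu(M)=\Q[s,b_1,b_2,\ldots]$ with $b_j$ of degree $2j$. The element $s$ acts by $1$ on $\Q$, so we may invert it. By Proposition \ref{prop:W}, $H_\bu(\cW)[s^{-1}]$ is an exterior algebra on a class of degree $1$. On it $s$ acts by $1$, and the $b_j$ act by zero for degree reasons.

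The $\Tor$-algebra is therefore exterior. It has one generator of degree $1$ in filtration zero, and one generator in filtration one in each of the degrees $1,3,5,\ldots$. Generators of filtration $\leq 1$ support no differentials. Hence $H_\bu(\overline{\cW})$ is freely generated by classes of degrees $1,1,3,5,7,\ldots$.

On the other hand, $\overline{\cW}_T$ is equivalent to the finite groupoid of ribbon graphs with edge set $T$ and without isolated vertices. So the spectral sequence \eqref{eq:E1} for $\overline{\cW}$ is concentrated in the row $q=0$. This row is a free dg algebra $\Sym(\sR/\sR_0)$, and the linear part of its differential is $\partial$. Choosing cycles which represent the free generators of its homology, we obtain a quasi-isomorphism to it from a free algebra with zero differential. A quasi-isomorphism between free graded commutative chain algebras generated in positive degrees induces a quasi-isomorphism on indecomposables. Thus $H_k(\sR/\sR_0)$ has dimension $2$ for $k=1$, dimension $1$ for odd $k\geq 3$, and vanishes otherwise.

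Finally, $\partial$ sends the graph with two vertices and one edge to the single vertex. So $H_0(\sR)=0$ and $H_1(\sR)=\Q$, and the higher groups are those of $\sR/\sR_0$. \hfill$\Box$

\subsection{Example computations}
The cohomology of $M_g$ for $g\leq 4$ is known independently \cite{Lo,To}, which provides a check. The non-zero groups $H^k_c(M_g)$ with $g\leq 4$ and $k\leq 14$ are as follows.
$$
\begin{array}{c|cccccc}
 & k=2 & k=6 & k=10 & k=12 & k=13 & k=14\\ \hline
g=1 & \Q(-1) & & & & & \\
g=2 & & \Q(-3) & & & & \\
g=3 & & \Q(0) & \Q(-5) & \Q(-6) & & \\
g=4 & & & & & \Q(-6) & \Q(-7)
\end{array}
$$
In degrees $k\leq 9$ no other genus contributes, and the table reproduces the weight graded pieces of $\sP^2$ and $\sP^6$. The resulting Betti numbers $1,1,1,3$ in degrees $0,2,4,6$ agree with Hain's computation for $X_3=A_3^{\Sat}$ \cite{Hai}.

The class in $H^{12}_c(M_3)$ is not hit by any differential, and $\sP^{12}=0$. So Theorem \ref{thm:B} forces a class of type $(6,6)$ in $H^{13}_c(M_g)$ for some $4\leq g\leq 6$. Tommasi's odd class on $M_4$ has exactly this degree and type.

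For $w=12$ and $w=16$, Corollary \ref{cor:B}(ii) gives the degrees $22$ and $30$ of the classes found in \cite{PW} and \cite{CLPW}, which lie in genus $9$ and $11$. Our argument does not determine the genus in which a general cusp form appears.

\end{document}
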